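\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{claim}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\poly}{\operatorname{poly}}

\title{Identity testing and exponential lower bounds\\ for depth-4 circuits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

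\begin{document}
\maketitle

\begin{abstract}
Sylvester-Gallai type theorems lead to identity tests for depth-4 circuits whose top fan-in and bottom fan-in are both bounded. We show how to go beyond these two restrictions in small characteristic. For every fixed prime $p$, the following hold over every field of characteristic $p$, finite or infinite.
\begin{itemize}
\item Depth-4 circuits of constant top fan-in and \emph{arbitrary bottom fan-in} have explicit hitting sets of quasi-polynomial size.
\item Depth-4 circuits of \emph{arbitrary top fan-in} and polylogarithmic bottom fan-in, and in particular depth-3 circuits, have explicit hitting sets of quasi-polynomial size, provided that the output has polylogarithmic individual degree.
\item There are explicit multilinear polynomials in $n$ variables that require depth-3 circuits of size $2^{\Omega(n)}$, respectively depth-4 circuits of size $2^{\Omega(n^{1/3})}$. No homogeneity, degree or fan-in assumption is made.
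\end{itemize}
Over a field such as $\overline{\F}_2$, the best previous lower bounds were quasi-polynomial, even for depth 3.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper studies depth-4 algebraic circuits, that is, expressions
\begin{equation}\label{eq:circuit}
C=\sum_{i=1}^{k}\prod_{j=1}^{m_i}g_{ij}\;,
\end{equation}
where each $g_{ij}\in\F[x_1,\ldots,x_n]$ is written as a sum of monomials. We call \eqref{eq:circuit} a $\Sigma^{[k]}\Pi\Sigma\Pi$ circuit, and $k$ its top fan-in. If every $g_{ij}$ has degree at most $r$, then it is a $\Sigma^{[k]}\Pi\Sigma\Pi^{[r]}$ circuit, and $r$ is its bottom fan-in. Depth-3 circuits are the case $r=1$. When $\F$ has small positive characteristic, we give an identity test that needs no bound on $r$, an identity test that needs no bound on $k$, and exponential lower bounds that need neither.

Our starting point is the program, described by Peleg and Shpilka \cite{PS22}, of derandomizing polynomial identity testing (PIT) for depth-4 circuits. We first recall this program and what is known outside its range. We then turn to lower bounds and state our results.

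\paragraph{Sylvester-Gallai type theorems and PIT:}
A \emph{hitting set} for a class of circuits is a set of points on which no nonzero polynomial of the class vanishes identically. Constructing one is the black-box version of PIT. Depth 4 is of special interest, since polynomial size hitting sets for it give quasi-polynomial size hitting sets for all circuits of polynomial degree \cite{AV08}.

Dvir and Shpilka \cite{DS07} connected PIT for depth-3 circuits of bounded top fan-in to the Sylvester-Gallai theorem, and this case now has polynomial size hitting sets over every field \cite{KS09,SS12}. Beecken, Mittmann and Saxena \cite{BMS13} and Gupta \cite{Gup14} proposed non-linear analogs, aimed at $\Sigma^{[k]}\Pi\Sigma\Pi^{[r]}$ circuits with $k$ and $r$ constant. Shpilka \cite{Shp20} proved the first such theorem, for quadratics, and \cite{PS22,GOS22} proved its robust version. In characteristic zero this approach has given polynomial time tests for $k=3$ and $r=2$ \cite{PS21}, for $k=3$ and constant $r$ \cite{GOS25}, and for constant $k$ and $r=2$ \cite{GOSSS26}. By a different method, Dutta, Dwivedi and Saxena \cite{DDS21} obtained quasi-polynomial size hitting sets when both $k$ and $r$ are bounded.

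\paragraph{PIT with unbounded fan-in:}
Much less is known once either bound is dropped. With $k=2$ and no bound on $r$, the problem is to decide whether two products of sparse polynomials are equal. Efficient tests for bounded $k$ and unbounded $r$ have required further assumptions, such as multilinear gates \cite{SV18}, or $k=2$ and factors of bounded individual degree \cite{BV22}. For general constant-depth circuits there are subexponential size hitting sets in characteristic zero \cite{LST21,AF22}. These do not carry over to small characteristic, because the passage from hardness to randomness there involves taking $p$-th roots (see \cite{And20}). To our knowledge, no quasi-polynomial time test was known for $\Sigma^{[2]}\Pi\Sigma\Pi$ circuits over any field.

\paragraph{Lower bounds:}
Grigoriev and Karpinski \cite{GK98} and Grigoriev and Razborov \cite{GR00} proved exponential lower bounds for depth-3 circuits over a \emph{fixed finite} field. Their arguments, like those of Razborov and Smolensky \cite{Raz87,Smo87} and the depth-5 results of \cite{KS17b,ABT26}, view polynomials as functions and depend on the field being small. Over infinite fields, exponential bounds are known for restricted circuits, for instance homogeneous depth-4 circuits \cite{KLSS17,KS17a} and depth-3 circuits whose linear forms involve few variables \cite{KS16}. The first superpolynomial bounds for unrestricted depth-3 and depth-4 circuits are due to Limaye, Srinivasan and Tavenas \cite{LST21}, and Forbes \cite{For24} extended them to every characteristic. These bounds are quasi-polynomial; for depth 3 they have the form $n^{\Omega(\sqrt{\log n})}$.

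\paragraph{Our results:}
Throughout, $\F$ is a field of characteristic $p>0$. The notions of size and explicitness are the usual ones, and are recalled in Section~\ref{sec:notation}. Our first theorem removes the bound on the bottom fan-in.

\begin{theorem}\label{thm:top}
For all $k,s\ge2$ there is an explicit hitting set of size $2^{(pk\log s)^{O(k)}}$ for $\Sigma^{[k]}\Pi\Sigma\Pi$ circuits of size $s$ over $\F$. For fixed $p$ and $k$ its size is $2^{O(\log^{2k}s)}$.
\end{theorem}

The second removes the bound on the top fan-in.

\begin{theorem}\label{thm:bottom}
For all $n\geq 2$ and $k,r,e\ge1$ there is an explicit hitting set of size $2^{\poly(p,\,r,\,e,\,\log n,\,\log k)}$ for the $n$-variate polynomials over $\F$ that have individual degree at most $e$ and are computed by $\Sigma^{[k]}\Pi\Sigma\Pi^{[r]}$ circuits.
\end{theorem}

The bound $e$ concerns only the output. The product gates may have any degree in each variable. For example, Theorem~\ref{thm:bottom} covers every depth-3 circuit whose output is multilinear.

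Theorem~\ref{thm:bottom} rests on a new lower bound. Let
\[
f_{d,b}=\prod_{i=1}^{d}\Big(y_i+\prod_{j=1}^{b}z_{ij}\Big)
\qquad\text{and}\qquad
F_{d,b}=\prod_{i=1}^{d}\Big(y_i+\prod_{j=1}^{b}(z_{ij}+z'_{ij})\Big)\;.
\]

\begin{theorem}\label{thm:lower}
The following hold over $\F$, for all $d,r\geq 1$.
\begin{enumerate}[label=(\roman*)]
\item If $b\ge128p^3r^2$, then every $\Sigma^{[k]}\Pi\Sigma\Pi^{[r]}$ circuit for $f_{d,b}$ has $k\ge\frac12\exp(d/384)$.
\item If $b\ge128p^3d^2$, then every depth-4 circuit \eqref{eq:circuit} for $F_{d,b}$ has size at least $\frac12\exp(d/384)$.
\end{enumerate}
For the smallest permitted $b$, and in terms of the number of variables $n$, this gives $2^{\Omega(n/p^3)}$ for depth-3 circuits and $2^{\Omega(n^{1/3}/p)}$ for depth-4 circuits.
\end{theorem}

\begin{remark}
Both polynomials have formulas of linear size, so they are projections of determinants and permanents of linear dimension \cite{Val79}. Hence the $n\times n$ determinant and permanent satisfy the same two bounds.
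\end{remark}

\begin{remark}\label{rem:zero}
Part (i) is false over $\C$. For constant $b$, the depth reduction of \cite{GKKS16} gives $f_{d,b}$ a depth-3 circuit of size $2^{\tilde O(\sqrt n)}$. So Theorem~\ref{thm:lower} shows that this depth reduction fails over every field of positive characteristic. On the other hand, both bounds hold, with $p=2$, for complex circuits whose constants are algebraic integers: reduce modulo a maximal ideal that contains $2$.
\end{remark}

\subsection{Proof idea}\label{sec:idea}

All three proofs use the Frobenius map to show that the logarithmic derivative of a product is simple, however many factors the product has.

For Theorem~\ref{thm:lower}, we regard $\F(\vy,\vz)$ as a vector space over the subfield $\F(\vy,\vz^p)$. Its monomial basis is indexed by $(\Z/p\Z)^m$, where $m$ is the number of $z$-variables. If $g$ has low degree, then $1/g=g^{p-1}/g^p$ is a \emph{scalar} multiple of a low degree polynomial. Consequently, each derivative of a product $T$ of such polynomials equals $T$ times an element of low degree. We multiply the derivatives by all monomials from a Hamming ball. For $T$, the dimension of the result is at most the volume of a slightly larger ball. For $f_{d,b}$ we get $2^d$ balls with different centers. The radius can be chosen so that these cover half of the space, while the enlarged ball covers an exponentially small part of it. This measure is a variant of shifted partial derivatives \cite{Kay12,KLSS17}, and the counting is in the spirit of \cite{Smo87}. The new ingredient is the choice of scalars, which takes over the role that the identity $a^{|\F|-1}=1$ plays for a small field.

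Theorem~\ref{thm:bottom} uses the generator of Kabanets and Impagliazzo \cite{KI04}, with the determinant as the hard polynomial. If the generator fails, then some nonzero multiple of $x-\det X$ has a small circuit. Following an idea from \cite{Bur04,AF22}, we avoid factoring by passing to a lowest order term. This term is a power $f_{d,b}^h$ with $h\le e$, and our lower bound applies to such powers.

For Theorem~\ref{thm:top}, we expand the circuit as a power series in a new variable $t$, and remove one term at a time by dividing and differentiating, as in \cite{DDS21}. It is folklore that in small characteristic, powers of a sparse polynomial have quasi-polynomially many monomials. So the logarithmic derivatives that arise are sparse. The difficulty is that differentiation loses everything when all terms are series in $t^p$. We then want to replace $t^p$ by $t$, but a product can be a series in $t^p$ although none of its factors is. We resolve this by showing that a sparse series is, to the required precision, a product of quasi-polynomially many binomials. A factorization into binomials does survive the replacement. The outcome is a sparse nonzero element in the ideal generated by the coefficients of the series, and it suffices to hit this element.

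\subsection{Discussion}\label{sec:discussion}

Our results do not apply in characteristic zero, where the Sylvester-Gallai theorems above are proved. By Remark~\ref{rem:zero}, this is unavoidable for Theorem~\ref{thm:lower}(i). Also, our hitting sets have quasi-polynomial size, whereas rank bounds give polynomial size in the cases that they cover.

The main question left open is whether the assumption on the individual degree in Theorem~\ref{thm:bottom} can be dropped. It is needed because our lower bound for $f_{d,b}^q$, where $q$ is a power of $p$, requires $b$ to grow polynomially with $q$. If polylogarithmic growth sufficed, then the proof would give quasi-polynomial size hitting sets for all depth-3 circuits in fixed characteristic. A second question is whether the exponent in Theorem~\ref{thm:top} can be made polynomial in $k$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic facts}\label{sec:notation}

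We write $[n]=\{1,\ldots,n\}$, and $\log$ is to base $2$. The products in \eqref{eq:circuit} are the \emph{terms} of the circuit; terms that equal zero are discarded. The circuit has \emph{size} at most $s$ if $s$ bounds the number of variables, the total number of monomials in the $g_{ij}$, and the degree of every term. This is polynomially related to the number of wires.

A hitting set of size at most $H$ is \emph{explicit} if, given $H$ distinct field elements, it can be listed with $\poly(H)$ operations. As usual, the points are taken from an extension when $\F$ is too small. Since a circuit over $\F$ is also a circuit over $\overline{\F}$, we assume in the proofs that $\F$ is algebraically closed.

Let $\sigma(a)$ be the sum of the base-$p$ digits of $a\in\N$. If $a<p^\nu$ then $\sigma(a)\le(p-1)\nu$. Legendre's formula states that the exponent of $p$ in $a!$ is $(a-\sigma(a))/(p-1)$.

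\begin{fact}\label{fact:power}
If a Laurent polynomial $g$ over $\F$ has at most $S$ monomials, then $g^a$ has at most $S^{\sigma(a)}$ monomials.
\end{fact}

Indeed, $g^a$ is a product of $\sigma(a)$ factors of the form $g^{p^i}$, each of which has as many monomials as $g$. We also need Witt's identity. For $\alpha\in\N^S$ write $|\alpha|=\sum_l\alpha_l$, and let $\mu$ be the M\"obius function.

\begin{fact}[\cite{Wit37}; see also \cite{Reu93}]\label{fact:witt}
For nonzero $\alpha\in\N^S$, the number
\[
M(\alpha)=\frac1{|\alpha|}\sum_{j\mid\gcd(\alpha)}\mu(j)\,\frac{(|\alpha|/j)!}{\prod_l(\alpha_l/j)!}
\]
is a nonnegative integer. In $\Z[[Z_1,\ldots,Z_S]]$ it holds that $1-\sum_lZ_l=\prod_{\alpha\ne0}(1-Z^\alpha)^{M(\alpha)}$.
\end{fact}

Finally, we use the Chernoff bound in the following form: a binomial random variable $X$ satisfies $\Pr[X\ge(1+\eta)\Ex X]\le\exp(-\eta^2\Ex X/3)$ for $0<\eta\le1$.

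\subsection{Weights and designs}

For a prime $P$ and $0\le a<P$, let $w(a,P)\in\{0,\ldots,P-1\}^n$ be the vector with entries $a^{i-1}\bmod P$. A vector $w$ gives the monomial $\vx^\alpha$ the weight $\sum_iw_i\alpha_i$.

\begin{fact}[\cite{KS01}]\label{fact:hash}
Given at most $S$ distinct Laurent monomials in $n$ variables and a prime $P>nS^2$, some $w(a,P)$ gives them distinct weights.
\end{fact}

\begin{proof}
Take the difference of two exponent vectors and divide it by the gcd of its entries. The result $\beta$ is nonzero modulo $P$. If the two weights agree, then $\sum_i\beta_ia^{i-1}\equiv0\pmod P$. Thus each pair excludes fewer than $n$ values of $a$.
\end{proof}

\begin{fact}[\cite{NW94}]\label{fact:design}
For $n,m\ge2$ one can construct in time $\poly(n,m)$ sets $S_1,\ldots,S_n\subseteq[2m^2]$ of size $m$, such that $|S_i\cap S_j|\le\lceil\log n\rceil$ for $i\ne j$.
\end{fact}

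For example, choose a prime between $m$ and $2m$, and take the graphs, over $m$ fixed points, of $n$ distinct polynomials of degree at most $\lceil\log n\rceil$ modulo this prime.

\section{Sparse series and split series}\label{sec:split}

Let $R=\F[x_1^{\pm1},\ldots,x_n^{\pm1}]$ and let $\theta=t\frac{d}{dt}$. The kernel of $\theta$ on $R[[t]]$ is $R[[t^p]]$. We call a monomial $\vx^\alpha t^a$ \emph{positive} if its $t$-degree $a$ is at least $1$.

\begin{definition}\label{def:split}
Let $S,K\ge1$ be integers. A series $U\in R[[t]]$ is \emph{$S$-sparse modulo $t^K$} if it has at most $S$ monomials of $t$-degree less than $K$. A series $U\in1+tR[[t]]$ is \emph{$S$-split modulo $t^K$} if
\[
U\equiv\prod_lU_l(\xi_l)\pmod{t^K}\;,
\]
where there are at most $S$ factors, each $\xi_l$ is a positive monomial, and each $U_l$ is a univariate power series over $\F$ with constant term $1$.
\end{definition}

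Both properties persist when $K$ is decreased. If $U$ is $S$-split and $U'$ is $S'$-split, then $UU'$ and $U/U'$ are $(S+S')$-split. In the next two claims $\nu\ge1$ is an integer with $K\le p^\nu$, and $\lambda=(p-1)\nu$.

\begin{claim}\label{cla:sparse-split}
If $U\in1+tR[[t]]$ is $S$-sparse modulo $t^K$, then it is $(SK)^{3\lambda}$-split modulo $t^K$.
\end{claim}

\begin{proof}
Write $U\equiv1-\sum_lc_l\xi_l$, with fewer than $S$ summands, where $c_l\in\F$ and the $\xi_l$ are positive monomials. Substitute $Z_l=c_l\xi_l$ in Fact~\ref{fact:witt}. Every factor becomes a series in one positive monomial, and the factors with $|\alpha|\ge K$ are $1$ modulo $t^K$.

Suppose that $|\alpha|<K$ and that $\alpha$ has at least $3\lambda$ nonzero entries. By Legendre's formula, the exponent of $p$ in each multinomial coefficient in the definition of $M(\alpha)$ is
\[
\frac{\sum_l\sigma(\alpha_l/j)-\sigma(|\alpha|/j)}{p-1}\ge\frac{3\lambda-\lambda}{p-1}=2\nu\;.
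\]
The exponent of $p$ in $|\alpha|$ is less than $\nu$, so $p^\nu$ divides $M(\alpha)$. In characteristic $p$ the corresponding factor is therefore a power of $1-(Z^\alpha)^{p^\nu}$, which is $1$ modulo $t^K$.

The remaining $\alpha$ have fewer than $3\lambda$ nonzero entries, each smaller than $K$. There are at most $(SK)^{3\lambda}$ such vectors.
\end{proof}

\begin{claim}\label{cla:split}
Let $U$ be $S$-split modulo $t^K$.
\begin{enumerate}[label=(\roman*)]
\item For every $a\in\F$, the series $a+\theta U/U$ is $SK$-sparse modulo $t^K$.
\item If $U=V(t^q)$, with $1\le q\le K$, then $V$ is $S$-split modulo $t^{\lfloor K/q\rfloor}$.
\item If $0\neq B\in R$ has at most $S'$ monomials, then $U(Bt)$ is $S\cdot(K^2(S')^{\lambda})^{3\lambda}$-split modulo $t^K$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $U\equiv\prod_lU_l(\xi_l)$ as in Definition~\ref{def:split}.

(i) The logarithmic derivative of $U_l(\xi_l)$ is a series in $\xi_l$ with no constant term. So it has at most $K-1$ monomials of $t$-degree less than $K$. Now sum over $l$.

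(ii) Replace each $\xi_l$ by the primitive monomial of which it is a power, and merge factors that have the same primitive monomial. Then the monomials $\xi_l^j$, over all $l$ and all $j\ge1$, are distinct. A univariate series with constant term $1$ can be written as $\prod_{j\ge1}(1-c_j\xi^j)$, by choosing $c_1,c_2,\ldots$ in turn. Hence
\[
U\equiv\prod_l\prod_{j\ge1}(1-c_{lj}\xi_l^j)\pmod{t^K}\;,
\]
and we may take $c_{lj}=0$ whenever $\xi_l^j$ has $t$-degree at least $K$.

We show that $c_{lj}\ne0$ only if $q$ divides the $t$-degree of $\xi_l^j$. Otherwise, let $a<K$ be the least $t$-degree that violates this. A product of two or more nonzero terms $c_{lj}\xi_l^j$ cannot have $t$-degree $a$, since its factors would have smaller degrees, all divisible by $q$. So the part of $U$ of $t$-degree $a$ is $-\sum c_{lj}\xi_l^j$, summed over the monomials of that degree. It is nonzero because these monomials are distinct. This contradicts $U\in R[[t^q]]$.

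Thus the $l$-th inner product is a series in $\xi_l^{j_l}$, where $j_l$ is the least positive integer for which the $t$-degree of $\xi_l^{j_l}$ is divisible by $q$. Replacing $t^q$ by $t$ gives the required factorization of $V$.

(iii) Modulo $t^K$, the substitution $t\mapsto Bt$ turns $U_l(\xi_l)$ into a sum of at most $K$ expressions, each a scalar times a monomial times some $B^a$ with $a<K$. By Fact~\ref{fact:power} this sum is $K(S')^\lambda$-sparse. Apply Claim~\ref{cla:sparse-split} to each $l$.
\end{proof}

\section{A hitting set for circuits of bounded top fan-in}\label{sec:top}

The \emph{degree} of a rational function $U\in\F(\vx)(t)$ is the larger of the $t$-degrees of its numerator and its denominator, in lowest terms. The degree of a sum, product or quotient is at most the sum of the degrees. If $U\ne0$, then $\deg(\theta U/U)\le2\deg U$, and $U$ vanishes at $t=0$ to order at most $\deg U$.

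\begin{definition}\label{def:sum}
A \emph{$(j,S,\Delta,K)$-sum} is a sum of at most $j$ terms $T_i=c_it^{a_i}U_i$ such that:
\begin{itemize}
\item $c_i\in R$ is nonzero and has at most $S$ monomials, and $0\le a_i\le\Delta$;
\item $U_i\in1+tR[[t]]$ is the expansion of a rational function of degree at most $\Delta$, and is $S$-split modulo $t^K$.
\end{itemize}
For $C\in R[[t]]$, let $I(C)$ be the ideal of $R$ generated by the coefficients of $C$.
\end{definition}

Fix $k,s\ge2$ and a prime $P$ with $s^3<P\le2s^3$. Set
\[
\Delta_0=sP,\qquad N=10^k\Delta_0,\qquad\nu=\lceil k\log_pN\rceil,\qquad\lambda=(p-1)\nu\;.
\]
All precisions $K$ below are at most $N^k\le p^\nu$, so Section~\ref{sec:split} applies with this $\lambda$. The next claim removes one term from a sum. We first deduce the theorem from it, and prove it in Section~\ref{sec:step}.

\begin{claim}\label{cla:step}
Let $2\le j\le k$, $1\le\Delta\le N/10$ and $S\ge N^k$. Let $C$ be a nonzero $(j,S,\Delta,N^j)$-sum. Then at least one of the following holds.
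\begin{enumerate}[label=(\roman*)]
\item $I(C)$ contains a nonzero element with at most $kS$ monomials.
\item There is a nonzero $(j-1,\,S^{20k\lambda^2},\,10\Delta,\,N^{j-1})$-sum $C'$ with $I(C')\subseteq I(C)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $C\ne0$ be as in \eqref{eq:circuit}, of size $s$. By Fact~\ref{fact:hash}, some $w=w(a,P)$ gives distinct weights to the distinct monomials of the $g_{ij}$. Let
\[
\hat C=C(t^{w_1}x_1,\ldots,t^{w_n}x_n)\in R[t]\;.
\]
This is nonzero, as setting $t=1$ shows. After the substitution, each $g_{ij}$ has a unique monomial of least $t$-degree. Factoring it out, with its coefficient, leaves an element of $1+tR[t]$ with at most $s$ monomials. Each term has at most $s$ factors and has $t$-degree at most $\Delta_0$. By Claim~\ref{cla:sparse-split}, $\hat C$ is a $(k,S_0,\Delta_0,N^k)$-sum, where $S_0=s(sN^k)^{3\lambda}$.

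Apply Claim~\ref{cla:step} for $j=k,k-1,\ldots,2$, with $\Delta=10^{k-j}\Delta_0$. Either case (i) occurs at some point, or we end with a single term $ct^aU$, whose ideal contains $c$. In both cases $I(\hat C)$ contains some $\Phi\ne0$ with at most
\[
S_*=k\cdot S_0^{(20k\lambda^2)^{k-1}}
\]
monomials.

Fix a prime $P'$ with $sS_*^2<P'\le2sS_*^2$. By Fact~\ref{fact:hash}, for some $w'=w(a',P')$ the ring homomorphism $R\to\F[u^{\pm1}]$ given by $x_i\mapsto u^{w'_i}$ does not kill $\Phi$. As $\Phi\in I(\hat C)$, it cannot kill all the coefficients of $\hat C$. Therefore
\[
C(t^{w_1}u^{w'_1},\ldots,t^{w_n}u^{w'_n})
\]
is a nonzero polynomial, of degree at most $sP'$ in each of $t$ and $u$. It does not vanish identically on $A\times A$, for any $A\subseteq\F$ of size $sP'+1$. Ranging over all $a$, $a'$ and all points of $A\times A$, we get an explicit hitting set of size at most $PP'(sP'+1)^2$.

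Finally, $\lambda=O(pk(k+\log s))$ and $\log S_0=O(\lambda k(k+\log s))$. This gives both of the stated bounds.
\end{proof}

\subsection{Proof of Claim~\ref{cla:step}}\label{sec:step}

\begin{proof}
Write $C=\sum_iT_i$ as in Definition~\ref{def:sum}. We modify $C$ in four steps, keeping the same notation in the first two.

\paragraph{Step 1: dividing.}
Assume that $a_1$ is the least of the $a_i$, and divide $C$ by $t^{a_1}U_1$. As $U_1$ is a unit of $R[[t]]$, this does not change $I(C)$. Now $T_1=c_1$, and every $U_i$ has degree at most $2\Delta$ and is $2S$-split modulo $t^{N^j}$. If no term depends on $t$, then $C=\sum_ic_i$ and case (i) holds. So assume that some term depends on $t$.

\paragraph{Step 2: replacing $t^q$ by $t$.}
Let $q$ be the largest power of $p$ such that all the terms lie in $R[[t^q]]$. Since $R$ is a domain, $q$ divides each $a_i$, and each $U_i$ lies in $R[[t^q]]$. For some $i$, either $a_i>0$, or $U_i-1$ is a nonzero rational function of degree at most $2\Delta$. Hence $q\le2\Delta$.

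Each $U_i$ is a rational function of $t^q$. Indeed, if $U_i=G/H$ for polynomials $G,H$ in $t$, then $H^q$ is a polynomial in $t^q$, and hence so is $GH^{q-1}=U_iH^q$.

Replace $t^q$ by $t$ everywhere. This preserves $I(C)$ and does not increase degrees. Since $N^j/q\ge5N^{j-1}$, Claim~\ref{cla:split}(ii) shows that every $U_i$ is now $2S$-split modulo $t^K$, for $K=2N^{j-1}$. By the maximality of $q$, some term $T_h$ now satisfies $\theta T_h\ne0$.

\paragraph{Step 3: differentiating.}
Let $\omega_i=\theta T_i/T_i=a_i+\theta U_i/U_i\in R[[t]]$. It has degree at most $4\Delta$, and by Claim~\ref{cla:split}(i) it is $2SK$-sparse modulo $t^K$. We have $\omega_1=0$ and $\omega_h\ne0$. The series $\theta C-\omega_1C$ and $\theta C-\omega_hC$ differ by $\omega_hC\ne0$. So for some $\omega\in\{\omega_1,\omega_h\}$,
\[
C_1=\theta C-\omega C=\sum_{i\in J}(\omega_i-\omega)T_i\ne0\;,
\qquad\text{where } J=\{i:\omega_i\ne\omega\}\;.
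\]
Note that $|J|\le j-1$ and $I(C_1)\subseteq I(C)$.

\paragraph{Step 4: restoring the form of the terms.}
For $i\in J$, the function $\omega_i-\omega$ has degree at most $8\Delta$. So we can write
\[
\omega_i-\omega=t^{b_i}\sum_{l\ge0}B_{il}t^l\;,\qquad B_{il}\in R,\quad B_{i0}\ne0,\quad b_i\le8\Delta\;.
\]
As $b_i+N^{j-1}\le K$, the $B_{il}$ with $l<N^{j-1}$ have at most $4SK\le S^2$ monomials altogether.

We cannot divide by $B_{i0}$ in $R$, so we rescale $t$. Let $B=\prod_{i\in J}B_{i0}$ and $C'=C_1(Bt)$. Then $C'\ne0$ and $I(C')\subseteq I(C_1)$. The term of $C'$ with index $i\in J$ is $c'_it^{a_i+b_i}U'_i$, where
\[
c'_i=c_iB_{i0}B^{a_i+b_i},\qquad U'_i=V_i\cdot U_i(Bt),\qquad
V_i=1+\sum_{l\ge1}B_{il}\,\frac{B}{B_{i0}}\,B^{l-1}t^l\in1+tR[[t]]\;.
\]

It remains to check the parameters. We have $a_i+b_i\le9\Delta$ and $\deg U'_i\le8\Delta+2\Delta$. Both $B$ and $B/B_{i0}$ are products of fewer than $k$ of the leading coefficients, so they have at most $S^{2k}$ monomials. By Fact~\ref{fact:power}, every $B^a$ with $a<N^k$ has at most $S^{2k\lambda}$ monomials. Thus $c'_i$ has at most $S^{3+2k\lambda}$ monomials.

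Now work modulo $t^{N^{j-1}}$, and recall that $N^{j-1}\le S$ and $k\ge2$. The series $V_i$ has at most $S^{2+2k+2k\lambda}\le S^{5k\lambda}$ monomials, so it is $S^{18k\lambda^2}$-split by Claim~\ref{cla:sparse-split}. By Claim~\ref{cla:split}(iii), $U_i(Bt)$ splits into at most $2S(S^{2+2k\lambda})^{3\lambda}\le S^{10k\lambda^2}$ factors. Hence $U'_i$ is $S^{20k\lambda^2}$-split, and case (ii) holds.
\end{proof}

\section{Exponential lower bounds}\label{sec:lower}

A polynomial has \emph{$z$-support} at most $r$ if each of its monomials involves at most $r$ distinct $z$-variables. For use in Section~\ref{sec:bottom}, we prove a bound that also covers powers of $f_{d,b}$ and lowest order terms. Theorem~\ref{thm:lower} needs only the case $h=q=1$, with no variable $t$.

\begin{theorem}\label{thm:power}
Let $d,h,r\ge1$, let $q$ be the largest power of $p$ that divides $h$, and let $b\ge128p^3q^5r^2$. Suppose that $G$ is a sum of $k$ products of polynomials in $\F[t,\vy,\vz]$ of $z$-support at most $r$, and that
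\[
G=t^a\big(c\cdot f_{d,b}^h+tG'\big)
\]
for some $a\ge0$, some nonzero $c\in\F$ and some polynomial $G'$. Then $k\ge\frac12\exp(d/384)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Part (i) is the case $G=f_{d,b}$. For part (ii), consider a circuit for $F_{d,b}$. We may assume that its size is less than $2^d$. Independently for each $(i,j)$, set a random one of $z_{ij},z'_{ij}$ to zero and rename the other $z_{ij}$. This turns $F_{d,b}$ into $f_{d,b}$. A monomial that involves at least $d$ of these variables survives with probability at most $2^{-d}$, so some choice kills all such monomials of the circuit. Apply Theorem~\ref{thm:power} with $r=d$.
\end{proof}

We now define the complexity measure. Set
\[
m=db,\qquad Q=pq,\qquad v=\frac{2b}{Q},\qquad\ell=m-\frac mQ-\frac{d\sqrt v}{8}\;.
\]
The assumption on $b$ says exactly that
\begin{equation}\label{eq:v}
\sqrt v\ge16\,qQr\;.
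\end{equation}

Let $\E\subseteq\F(t,\vy,\vz)$ be the subfield generated over $\F$ by $t$, the $y_i$, and the powers $z_{ij}^Q$. The monomials $\vz^\alpha$ with $\alpha\in\{0,\ldots,Q-1\}^m$ form a basis of $\F(t,\vy,\vz)$ over $\E$. Monomials whose exponents agree modulo $Q$ are proportional over $\E$, so we index this basis by $(\Z/Q\Z)^m$. Let $\wt(\alpha)$ be the number of entries of $\alpha$ that are nonzero modulo $Q$. For real $\rho\ge0$, let
\[
V_\rho=\operatorname{span}_\E\{\vz^\alpha:\wt(\alpha)\le\rho\}\;.
\]
Then $V_\rho\cdot V_{\rho'}\subseteq V_{\rho+\rho'}$, and every polynomial of $z$-support at most $r$ lies in $V_r$.

\begin{definition}
For $g\in\F[t,\vy,\vz]$ and $S\subseteq[d]$, let $D_Sg$ be the coefficient of the monomial $\prod_{i\in S}\tau_i^q$ in $g(t,\vy+\boldsymbol\tau,\vz)$. Define
\[
\Gamma(g)=\dim_\E\sum_{S\subseteq[d]}V_\ell\cdot D_Sg\;.
\]
\end{definition}

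When $q=1$, $D_S$ is the usual mixed partial derivative. Since $D_S$ is linear, $\Gamma(g+g')\le\Gamma(g)+\Gamma(g')$. The following two claims are proved in Sections~\ref{sec:product} and~\ref{sec:hard}.

\begin{claim}\label{cla:product}
If $T$ is a product of any number of polynomials of $z$-support at most $r$, then $\Gamma(T)\le\exp(-d/384)\cdot Q^m$.
\end{claim}

\begin{claim}\label{cla:hard}
If $d\ge128$, then $\Gamma(f_{d,b}^h)\ge Q^m/2$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
If $d<128$ then the bound is below $1$ and there is nothing to prove. Otherwise, note that $\Gamma(g)$ is the rank of the matrix whose rows are the coordinate vectors of the polynomials $\vz^\alpha D_Sg$, for $\wt(\alpha)\le\ell$ and $S\subseteq[d]$. Its entries are polynomials in $t$, $\vy$ and the $z_{ij}^Q$. Setting $t=0$ in the matrix of $G/t^a$ gives the matrix of $c\cdot f_{d,b}^h$, and this cannot increase the rank. As $t\in\E$, we obtain
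\[
Q^m/2\le\Gamma(f_{d,b}^h)\le\Gamma(G/t^a)=\Gamma(G)\le k\exp(-d/384)\,Q^m\;.\qedhere
\]
\end{proof}

\subsection{Proof of Claim~\ref{cla:product}}\label{sec:product}

\begin{proof}
Let $T=\prod_jg_j\ne0$ and write $g_j(t,\vy+\boldsymbol\tau,\vz)=\sum_\gamma g_{j\gamma}\boldsymbol\tau^\gamma$. Every $g_{j\gamma}$ has $z$-support at most $r$. Since $Q$ is a power of $p$, we have $g_j^Q\in\E$. Therefore
\[
\frac{g_{j\gamma}}{g_j}=\frac{1}{g_j^Q}\cdot g_{j\gamma}\,g_j^{Q-1}\in V_{Qr}\;.
\]
Consider the expansion
\[
T(t,\vy+\boldsymbol\tau,\vz)=T\cdot\prod_j\Big(1+\sum_{\gamma\ne0}\frac{g_{j\gamma}}{g_j}\,\boldsymbol\tau^\gamma\Big)\;.
\]
The monomial $\prod_{i\in S}\tau_i^q$ has degree at most $qd$, so each contribution to its coefficient involves at most $qd$ of the ratios $g_{j\gamma}/g_j$. Thus $D_ST\in T\cdot V_{qQrd}$ for every $S$, and $\Gamma(T)\le\dim V_{\ell+qQrd}$.

By \eqref{eq:v}, a vector $\alpha$ with $\wt(\alpha)\le\ell+qQrd$ has at least $m/Q+d\sqrt v/16$ zero entries. For uniform $\alpha\in(\Z/Q\Z)^m$, the number of zero entries is binomial with mean $m/Q=dv/2$. The Chernoff bound with $\eta=1/(8\sqrt v)$ gives
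\[
\frac{\dim V_{\ell+qQrd}}{Q^m}\le\exp\Big(-\frac13\cdot\frac1{64v}\cdot\frac{dv}2\Big)=\exp(-d/384)\;.\qedhere
\]
\end{proof}

\subsection{Proof of Claim~\ref{cla:hard}}\label{sec:hard}

\begin{proof}
Write $f=f_{d,b}$, $M_i=\prod_jz_{ij}$ and $h=qh'$, so that $h'\ne0$ in $\F$. Then $f^h=\prod_i(y_i^q+M_i^q)^{h'}$, and
\[
D_S(f^h)=(h')^{|S|}\cdot f^{h-q}\cdot\prod_{i\notin S}(y_i^q+M_i^q)\;.
\]
The common factor $f^{h-q}$ does not affect dimensions. Since $y_i\in\E$, the products $\prod_{i\notin S}(y_i^q+M_i^q)$ have the same $\E$-span as the monomials $\prod_{i\in I}M_i^q$, for $I\subseteq[d]$. Let $\mathbf 1_I\in\{0,1\}^m$ be the indicator of the pairs $(i,j)$ with $i\in I$. It follows that
\begin{equation}\label{eq:balls}
\Gamma(f^h)=\#\Big\{\alpha\in(\Z/Q\Z)^m:\ \min_{I\subseteq[d]}\wt(\alpha-q\mathbf 1_I)\le\ell\Big\}\;.
\end{equation}

Choose $\alpha$ uniformly. Let $X_i$ be the number of $j$ with $\alpha_{ij}=0$, let $X'_i$ be the number of $j$ with $\alpha_{ij}=q$, and let $Y_i=\max(X_i,X'_i)$. The minimum in \eqref{eq:balls} equals $m-\sum_iY_i$. So we have to show that $\sum_iY_i\ge m/Q+d\sqrt v/8$ with probability at least $1/2$.

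The difference $W=X_i-X'_i$ is a sum of $b$ independent variables, each equal to $1$ with probability $1/Q$, to $-1$ with probability $1/Q$, and to $0$ otherwise. Hence $\Ex W^2=v$ and $\Ex W^4\le v+3v^2\le4v^2$. By H\"older's inequality,
\[
\Ex|W|\ge\frac{(\Ex W^2)^{3/2}}{(\Ex W^4)^{1/2}}\ge\frac{\sqrt v}2\;.
\]
As $Y_i=(X_i+X'_i+|W|)/2$, we get $\Ex Y_i\ge b/Q+\sqrt v/4$. In addition,
\[
\operatorname{Var}Y_i\le\Ex(Y_i-b/Q)^2\le\operatorname{Var}X_i+\operatorname{Var}X'_i\le v\;.
\]
The $Y_i$ are independent, so their sum has mean at least $m/Q+d\sqrt v/4$ and variance at most $dv$. By Chebyshev's inequality, it is smaller than $m/Q+d\sqrt v/8$ with probability at most $64/d\le1/2$.
\end{proof}

\section{A hitting set for circuits of unbounded top fan-in}\label{sec:bottom}

Fix $n,k,r,e$ as in Theorem~\ref{thm:bottom}, and set
\[
r'=r\lceil\log n\rceil,\qquad b=128p^3e^5(r')^2,\qquad d=\lceil384\ln(4k)\rceil,\qquad m=db\;.
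\]
Let $X$ be an $m\times m$ matrix of variables and let $x$ be one more variable. The theorem follows from the next claim, which we prove in Section~\ref{sec:root}.

\begin{claim}\label{cla:root}
Let $H(X,x)\ne0$ have degree at most $e$ in $x$. Suppose that $H$ is a sum of $k$ products of polynomials of degree at most $r'$. Then $H(X,\det X)\ne0$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:bottom}]
By Fact~\ref{fact:design}, there are sets $S_1,\ldots,S_n\subseteq[2m^4]$ of size $m^2$ whose pairwise intersections have size at most $\lceil\log n\rceil$. Introduce variables $u_1,\ldots,u_{2m^4}$. Arrange the variables indexed by $S_i$ in an $m\times m$ matrix, and let $G_i$ be its determinant.

Let $C\ne0$ be a polynomial as in the theorem. We show that $C(G_1,\ldots,G_n)\ne0$. If not, then for some $i$,
\[
C(G_1,\ldots,G_{i-1},x_i,\ldots,x_n)\ne0
\qquad\text{and}\qquad
C(G_1,\ldots,G_i,x_{i+1},\ldots,x_n)=0\;.
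\]
Assign field elements to $x_{i+1},\ldots,x_n$ and to the $u_l$ with $l\notin S_i$, so that the first polynomial stays nonzero. Call the result $H(X,x)$, where $X$ is the matrix of $S_i$ and $x=x_i$. Then $H(X,\det X)=0$, and $H$ has degree at most $e$ in $x$. Each $G_j$ with $j<i$ has become a multilinear polynomial in at most $\lceil\log n\rceil$ entries of $X$. So $H$ is a sum of $k$ products of polynomials of degree at most $r'$. This contradicts Claim~\ref{cla:root}.

The nonzero polynomial $C(G_1,\ldots,G_n)$ has degree at most $ne$ in each $u_l$. Hence, for any $A\subseteq\F$ of size $ne+1$, the image of $A^{2m^4}$ under $(G_1,\ldots,G_n)$ is a hitting set. It is explicit, and its size is at most $(ne+1)^{2m^4}$, where $m=O(p^3e^5r^2\log^2n\cdot\log(2k))$.
\end{proof}

\subsection{Proof of Claim~\ref{cla:root}}\label{sec:root}

\begin{proof}
Suppose that $H(X,\det X)=0$. Then we can write
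\[
H=(x-\det X)^h\cdot H_0(X,x)\;,\qquad 1\le h\le e,\quad H_0(X,\det X)\ne0\;.
\]
As $\F$ is infinite, there is an invertible matrix $A$ over $\F$ with $H_0(A,\det A)\ne0$.

Consider the following directed graph. Start with vertices $v_1,\ldots,v_d$, indexed cyclically. Join $v_i$ to $v_{i+1}$ by an edge labeled $t^by_i$, and also by a path through $b-1$ new vertices whose edges are labeled $tz_{i1},\ldots,tz_{ib}$. The graph has $db=m$ vertices. Let $L$ be its labeled adjacency matrix. The determinant of $I-L$ is a sum over all collections of vertex-disjoint cycles, in which a collection contributes the product of its labels, with a factor of $-1$ for each cycle. In our graph every cycle passes through all the $v_i$, and chooses one of the two routes at each of them. Therefore
\[
\det(I-L)=1-t^mf_{d,b}\;.
\]

Let $G=H(A(I-L),\det A)$. Since $L$ vanishes at $t=0$,
\[
G=(\det A\cdot t^mf_{d,b})^h\cdot H_0(A(I-L),\det A)=t^{mh}\big(c\cdot f_{d,b}^h+tG'\big)\;,
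\]
where $c=(\det A)^hH_0(A,\det A)\ne0$ and $G'$ is a polynomial. The entries of $A(I-L)$ have degree at most $1$ in $\vz$. So $G$ is a sum of $k$ products of polynomials of $z$-support at most $r'$. The largest power of $p$ that divides $h$ is at most $e$, so our choice of $b$ satisfies the hypothesis of Theorem~\ref{thm:power}. We conclude that $k\ge\frac12\exp(d/384)\ge2k$, a contradiction.
\end{proof}

\end{document}
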